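\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lt}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\title{Unmarked simple spectral rigidity for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hitchin representation of a closed surface group of genus at least $3$ is determined by the set of traces of its simple closed curves, up to homeomorphisms of the surface, conjugation, and duality. The same holds for the set of spectral radii. No marking, multiplicities, or genericity assumption is needed, and either set also determines the genus and the dimension. The main step recognizes families of Dehn twists inside these sets of numbers.
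\end{abstract}

\maketitle

\section{Introduction}

Bridgeman--Canary--Labourie \cite{BCL} proved that a Hitchin representation of a closed surface group of genus at least $3$ is determined by the function assigning to each simple closed curve its trace, or its spectral radius. We show that the set of values of either function is already enough.

All surfaces below are closed, connected, orientable, and of genus at least $2$. A representation $\rho\colon\pi_1(S)\to\PSL_N(\R)$, with $N\geq2$, is \emph{Hitchin} if it can be deformed to the composition of a Fuchsian representation with an irreducible representation of $\PSL_2(\R)$. Each $\rho(\gamma)$ then has a lift to $\SL_N(\R)$ with positive eigenvalues, and the trace $\tr$ and spectral radius $\lambda$ refer to this lift. As $\gamma$ runs over the oriented essential simple closed curves, the numbers $\tr\rho(\gamma)$ form the \emph{simple trace set} of $\rho$, and the numbers $\lambda(\rho(\gamma))$ form its \emph{simple radius set}. The dual representation $\rho^*(\gamma)=\rho(\gamma^{-1})^{T}$ is Hitchin and has the same two sets.

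\begin{mainthm}\label{thm:main}
Let $\rho\colon\pi_1(S)\to\PSL_N(\R)$ and $\sigma\colon\pi_1(S')\to\PSL_{N'}(\R)$ be Hitchin representations, where at least one of $S$ and $S'$ has genus at least $3$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\rho$ and $\sigma$ have the same simple trace set.
\item[(ii)] $\rho$ and $\sigma$ have the same simple radius set.
\item[(iii)] $N=N'$, and there is a homeomorphism $f\colon S\to S'$ such that $\sigma\circ f_*$ is conjugate in $\PGL_N(\R)$ to $\rho$ or to $\rho^*$.
\end{enumerate}
\end{mainthm}

The corresponding statement for all closed curves fails in every dimension, by the Fuchsian examples of Vign\'eras \cite{Vig} and Sunada \cite{Sun}. For simple curves and $N=2$, Maungchang \cite{Mau} and Aougab--Lahn--Loving--Miller \cite{ALLMa} showed that certain Sunada pairs are generically distinguished. Baik--Choi--Kim \cite{BCK} showed that a generic hyperbolic surface is determined by its simple lengths counted with multiplicity; see also \cite{BLS}.

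Our main concern is higher rank. Here Aougab--Lahn--Loving--Miller \cite{ALLMb} proved that two non-isomorphic covers of a surface are distinguished by the simple traces of a generic representation into $\SL_N$, for an $N$ depending on the surface and the degrees. Theorem~\ref{thm:main} applies to every $N$ and every Hitchin representation, and the surfaces need not cover a common base. For covers it gives an exact criterion.

\begin{maincor}
Let $X$ and $Y$ be finite covers of $S$, and let $\rho\colon\pi_1(S)\to\PSL_N(\R)$ be Hitchin. The restrictions of $\rho$ to $\pi_1(X)$ and $\pi_1(Y)$ have the same simple trace set if and only if $\rho(\pi_1(X))$ is conjugate in $\PGL_N(\R)$ to $\rho(\pi_1(Y))$ or to $\rho^*(\pi_1(Y))$.
\end{maincor}

Indeed, the restrictions are Hitchin and faithful, isomorphisms of surface groups are induced by homeomorphisms, and a non-trivial cover has genus at least $3$.

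We deduce Theorem~\ref{thm:main} from the next result, which holds in every genus. Throughout, $F$ denotes a fixed one of the two functions $\tr$ and $\lambda$. For a multicurve $P$ and $n\in\Z^P$, let $T_P^n$ be the corresponding product of left Dehn twists. The function $n\mapsto F(\rho(T_P^n\gamma))$ has a natural extension to $\R^P$, described in Section~\ref{sub:twist}.

\begin{mainthm}\label{thm:twist}
Let $\rho$ and $\sigma$ be Hitchin representations of $\pi_1(S)$ and $\pi_1(S')$. Suppose that all but finitely many values of $F\circ\rho$ on simple curves are values of $F\circ\sigma$ on simple curves. Let $\gamma$ be a simple curve on $S$ crossing every component of a non-empty multicurve $P$. Then there are a simple curve $\beta$ on $S'$, a multicurve $P'$ whose components all cross $\beta$, and an affine map $m\colon\R^P\to\R^{P'}$ taking some integer point to an integer point, such that
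\[
F\bigl(\rho(T_P^n\gamma)\bigr)=F\bigl(\sigma(T_{P'}^{m(n)}\beta)\bigr)\qquad\text{for all }n\in\R^P .
\]
\end{mainthm}

Several ideas in the proofs have precedents. McShane--Rivin \cite{MR} found that the length norm of a punctured torus is very flat in most directions, and its geometry is related to multiplicities in \cite{DLN}. Mirzakhani \cite{Mir} proved that hyperbolic length is convex in train track coordinates. In higher rank a curve and its inverse can have different lengths, so we prove quantitative versions of both properties for oriented curves, using totally positive matrices. We combine them with a count of Birman--Series \cite{BS} and an induction on dimension in the spirit of Bombieri--Pila \cite{BP}. Recovering matrices from a twist family is the strategy of \cite{BCL} in the marked setting, and twist families are also used in \cite{BCK}.

We do not prove Theorem~\ref{thm:main} when both surfaces have genus $2$. That case is also excluded in \cite{BCL}.

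\subsection{Organization of paper}

Section~\ref{sec:prelim} collects facts about positivity and train tracks. Theorem~\ref{thm:twist} is proved in Section~\ref{sec:twist} and Theorem~\ref{thm:main} in Section~\ref{sec:rigidity}. Appendices~\ref{app:zeros} and~\ref{app:pants} contain two independent lemmas, on exponential sums and on pairs of pants.

\section{Preliminaries}\label{sec:prelim}

We give each surface an orientation and an auxiliary hyperbolic metric.

\subsection{Positivity}\label{sub:positivity}

A \emph{gate} is a geodesic in the universal cover together with a direction in which to cross it. It has a left endpoint, a right endpoint, and an open \emph{front arc} in the circle at infinity. We write $G\prec G'$ if the closure of the front arc of $G'$ lies in the front arc of $G$. A matrix is \emph{totally positive} if all its minors are positive.

\begin{theorem}[{Labourie \cite{Lab06}, Fock--Goncharov \cite{FG}}]\label{thm:positive}
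A Hitchin representation $\rho$ has a continuous equivariant map $\xi=(\xi^1,\dots,\xi^N)$ from the circle at infinity to the complete flags of $\R^N$ with the following properties.
\begin{enumerate}
\item[(i)] Distinct points have transverse flags. For $\gamma\neq1$, the matrix $\rho(\gamma)$ has distinct positive eigenvalues, and $\xi(\gamma^+)$ is its attracting flag.
\item[(ii)] Let $G$ be a gate with left endpoint $x$ and right endpoint $y$. There is a basis whose $i$-th vector spans $\xi^i(x)\cap\xi^{N-i+1}(y)$, and in which $\xi^1(z)$ is spanned by a positive vector for every $z$ in the front arc. Let $B_G$ be the matrix of any such basis, scaled to have determinant $\pm1$.
\item[(iii)] If $G\prec G'$, then one of $\pm B_G^{-1}B_{G'}$ is totally positive.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) express the positivity of $\xi$. Advancing the right endpoint changes the basis by a totally positive upper triangular matrix, and advancing the left endpoint changes it by a lower triangular one. Note that the first and last columns of $B_G$ span $\xi^1(x)$ and $\xi^1(y)$, while the first and last rows of $B_G^{-1}$ have kernels $\xi^{N-1}(y)$ and $\xi^{N-1}(x)$.

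\subsection{Twist families}\label{sub:twist}

Let $\gamma\in\pi_1(S)$ cross every component of a multicurve $P$, and put $r=i(\gamma,P)$. The axis of $\gamma$ crosses the lifts of $P$ in a sequence of gates $G_j\prec G_{j+1}$, with $G_{j+r}=\gamma G_j$. Let $c(j)$ be the component of $P$ below $G_j$. Let $x_j$ be the generator of the stabilizer of $G_j$ that translates towards its left endpoint. Then $T_P^n\gamma$ is represented by $x_1^{n_{c(1)}}\cdots x_r^{n_{c(r)}}\gamma$. Since $\rho(x_j)$ has real powers, we can define
\[
\rho(T_P^n\gamma)=\rho(x_1)^{n_{c(1)}}\cdots\rho(x_r)^{n_{c(r)}}\rho(\gamma),\qquad n\in\R^P.
\]
Take $B_{G_{r+1}}=\rho(\gamma)B_{G_1}$. In the basis $B_{G_1}$, and up to sign, this matrix is
\begin{equation}\label{eq:normal}
D_1^{n_{c(1)}}M_1\cdots D_r^{n_{c(r)}}M_r .
\end{equation}
Here $M_j=\pm B_{G_j}^{-1}B_{G_{j+1}}$ is totally positive, $D_j$ is diagonal with strictly decreasing positive entries, and all determinants are $1$. Replacing $\gamma$ by an integer twist multiplies each $M_j$ by the corresponding power of $D_j$, and so translates the parameter.

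Because the entries of the $M_j$ are positive,
\begin{equation}\label{eq:growth}
\log F\bigl(D_1^{t_1}M_1\cdots D_r^{t_r}M_r\bigr)=\sum_j\log\|D_j^{t_j}\|+O(1)\qquad(t\in\R^r).
\end{equation}
Moreover, $D_j^t/\|D_j^t\|$ converges exponentially fast to a coordinate projection as $t\to\pm\infty$. If some of the diagonal factors are replaced by such projections, the product has rank one and positive trace. At such a matrix $F$ is smooth and takes the same value as the trace.

\subsection{Train tracks}\label{sub:tracks}

We use the following facts from Penner--Harer \cite{PH}. Finitely many trivalent birecurrent tracks carry all simple closed curves on a given surface. Each such track has arbitrarily long and nearly geodesic branches in a suitable hyperbolic metric. In the universal cover, train paths are uniform quasigeodesics, two train paths meet in a connected set, and two train rays which diverge have distinct endpoints. Thus two bi-infinite train paths have \emph{linked} endpoints exactly when one joins the other from one side and leaves it on the opposite side.

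We regard a track as a directed graph. Its \emph{edges} are the oriented branches, and its vertices are the switches equipped with a direction of travel. A vertex is either a \emph{merge}, with two incoming edges and one outgoing edge, or a \emph{split}, with the reverse. In both cases we call the two edges $\lt$ and $\rt$, for left and right. The length $|w|$ of a path is its number of edges. A path \emph{occurs} in a closed path $\beta$ if it is a subpath of the periodic path $\beta^\infty$. The \emph{weights} of $\beta$ count how often it uses each edge. A closed path is \emph{simple} if it comes from a carried oriented simple closed curve.

\begin{lemma}[{cf.\ \cite{BS}}]\label{lem:BS}
At most $(s+2)^C$ paths of length at most $s$ occur in simple closed paths, where $C$ depends only on the track.
\end{lemma}

\begin{proof}
Number the strands along each edge from left to right. The next edge taken by a strand, and its number there, are found by comparing its number with a weight and by adding or subtracting a weight. So its next $s$ edges are determined by the initial edge and by the signs of linear forms in the initial number and the weights, with integer coefficients of size at most $s+1$. Polynomially many forms in a fixed number of variables have polynomially many sign patterns.
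\end{proof}

Now let $\sigma$ be Hitchin. At each vertex of the lifted track, take the gate orthogonal to the track. With long, nearly geodesic branches, each edge $e$ leads from a gate $G$ to a gate $G'\succ G$. Choosing bases equivariantly, we obtain a totally positive matrix $M_e=\pm B_G^{-1}B_{G'}$ of determinant $1$ for each edge of the track. Write $M_w$ for the product along a path $w$. For a closed path $\beta$, the matrix $M_\beta$ is conjugate to $\sigma(\beta)$.

\section{Twist families in the simple spectrum}\label{sec:twist}

This section proves Theorem~\ref{thm:twist}. Until Section~\ref{sub:proof2}, we fix $\sigma$ and one track on $S'$, and put $\ell(\beta)=\log\lambda(M_\beta)$. Positive constants $c$ and $C$ depend only on these data and may change from line to line.

\subsection{Crossings and length}

For a non-trivial path $w$ with $M=M_w$, let
\[
\Delta(w)=\max_{i,j,k,l}\log\frac{M_{ik}M_{jl}}{M_{il}M_{jk}} ,
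\]
and let $\Delta(w)=\infty$ if $w$ is trivial. This is the diameter, in Hilbert's projective metric, of the image of the positive cone under $M$ or $M^T$. By Birkhoff's theorem \cite{Bir}, both matrices contract that metric by the factor $\tanh(\Delta(w)/4)$. Hence there is $\kappa<1$ such that
\begin{equation}\label{eq:contract}
\Delta(ew),\ \Delta(we)\leq\kappa\,\Delta(w),\qquad \Delta(w)\geq e^{-C|w|}.
\end{equation}
The lower bound holds because $2\times2$ minors of $M_w$ are at least $e^{-C|w|}$, by the Cauchy--Binet formula. Contraction also shows that the second eigenvalue of $M_\beta$ is at most $\kappa^{|\beta|}$ times the first. As $\det M_\beta=1$, we get
\begin{equation}\label{eq:length}
c|\beta|\leq\ell(\beta)\leq C|\beta|,\qquad 0\leq\log\tr M_\beta-\ell(\beta)\leq C\kappa^{|\beta|}.
\end{equation}

A \emph{system} $U$ is a finite collection of closed paths, not necessarily simple, with repetitions allowed. Its weights, $|U|$, and $\ell(U)$ are defined by summation. Let $\#_w(U)$ be the number of positions in $U$ at which an occurrence of $w$ begins.

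A path $w$ from a merge to a split is a \emph{crossing} of $U$ if both $\lt w\rt$ and $\rt w\lt$ occur in $U$. Let $\Delta(U)$ be the largest value of $\Delta$ on a crossing, or $0$ if there is none. A single simple closed path has no crossings.

\begin{lemma}\label{lem:flat}
Let $U$ and $V$ be systems with the same weights and with $\Delta(U),\Delta(V)\leq\varepsilon$. Then $\#_{ewf}(U)=\#_{ewf}(V)$ whenever $e,f$ are edges and $\Delta(w)>\varepsilon$. Moreover, $|\ell(U)-\ell(V)|\leq C|U|\varepsilon$.
\end{lemma}

\begin{proof}
We induct on $|w|$. If $w$ does not run from a merge to a split, then $\#_{ewf}$ equals $\#_{wf}$ or $\#_{ew}$. This covers trivial $w$. Otherwise the four numbers $\#_{ewf}$ form a $2\times2$ table. Its row and column sums agree for $U$ and $V$ by induction. Since $w$ is not a crossing, an off-diagonal entry vanishes, and a non-negative table with this property is determined by those sums.

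Put $s(w)=\log(M_w)_{11}$, and define
\[
\psi(e)=s(e),\qquad \psi(ewf)=s(ewf)-s(ew)-s(wf)+s(w).
\]
Then $|\psi(ewf)|\leq\Delta(w)$, and $s(w)$ is the sum of $\psi$ over all non-trivial subpaths of $w$. Since $\ell(\beta)=\lim s(\beta^n)/n$, it follows that $\ell(U)=\sum_y\psi(y)\#_y(U)$. By \eqref{eq:contract}, the paths $y=ewf$ with $\Delta(w)\leq\varepsilon$ that begin at a given position contribute at most $\varepsilon/(1-\kappa)$ in absolute value. All other terms agree for $U$ and $V$.
\end{proof}

\begin{lemma}\label{lem:convex}
If the systems $U$ and $V$ have the same weights, then
\[
\ell(U)-\ell(V)\geq c\,\Delta(U)-C|V|\,\Delta(V).
\]
\end{lemma}

\begin{proof}
We show that if $w$ is a crossing of $U$, then some system $U'$ with the same weights has $\ell(U')\leq\ell(U)-c\Delta(w)$. Only finitely many systems have these weights. Repeating the step therefore gives a system $U_0$ without crossings such that $\ell(U_0)\leq\ell(U)-c\Delta(U)$, and Lemma~\ref{lem:flat} compares $U_0$ with $V$.

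Work in the basis attached to a vertex. A forward ray with endpoint $z$ determines a positive unit vector $u$ spanning $\xi^1(z)$. A backward ray determines a positive unit covector $\theta$ whose kernel is the hyperplane of the flag at its endpoint. Let $\theta_\lt,\theta_\rt$ come from rays entering $w$ along $\lt,\rt$, and let $u_\lt,u_\rt$ come from rays leaving $w$ along $\lt,\rt$. The endpoints of each pair of rays bound a gate. By Theorem~\ref{thm:positive}(iii), all coordinates of $u_\lt\wedge u_\rt$ and $\theta_\rt\wedge\theta_\lt$ are positive, and by compactness they are at least $c$. The Cauchy--Binet formula shows that
\[
(\theta_\lt M_wu_\rt)(\theta_\rt M_wu_\lt)-(\theta_\lt M_wu_\lt)(\theta_\rt M_wu_\rt)
\]
is at least $c$ times the largest $2\times2$ minor of $M_w$. The entries of $M_w$ have uniformly bounded ratios, since its first and last factors belong to a finite set of positive matrices. Hence
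\begin{equation}\label{eq:gain}
\log\frac{(\theta_\lt M_wu_\rt)(\theta_\rt M_wu_\lt)}{(\theta_\lt M_wu_\lt)(\theta_\rt M_wu_\rt)}\geq c\,\Delta(w).
\end{equation}

Let $x$ and $y$ be closed paths based at the same vertex. Write $u_x$ and $\theta_x$ for the vector and covector of the periodic rays along $x$; these are the leading eigenvectors of $M_x$. We have $M_xu_{yx}=a\,u_{xy}$ and $M_yu_{xy}=b\,u_{yx}$ with $ab=\lambda(M_{xy})$. Applying $\theta_x$ and $\theta_y$ gives
\begin{equation}\label{eq:surgery}
\ell(x)+\ell(y)-\ell(xy)=\log\frac{\theta_x(u_{xy})\,\theta_y(u_{yx})}{\theta_x(u_{yx})\,\theta_y(u_{xy})} .
\end{equation}

Cut $U$ at the initial vertex of $w$ in one occurrence of $\lt w\rt$ and one of $\rt w\lt$. If both cuts lie on one closed path, they write it as $xy$, and we replace it by $x$ and $y$. The two crossing strands then give the denominator in \eqref{eq:surgery}, so \eqref{eq:gain} gives the required decrease.

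Otherwise the cuts base two closed paths $x$ and $y$, and we replace them by $xy$. Since $w$ is a prefix of both $xw$ and $yw$, it is a prefix of every infinite product of $x$ and $y$. So $(xy)^\infty$ and $x^\infty$ both begin with $xw$, and they leave $w$ by the same edge. The same holds for $(yx)^\infty$ and $y^\infty$. Now the numerator in \eqref{eq:surgery} is the crossing one, and \eqref{eq:gain} applies again.
\end{proof}

\subsection{Separating curves by their crossings}

The bound in the next lemma does not depend on the initial size of $\Delta(A)$.

\begin{lemma}\label{lem:partition}
For each integer $s\geq0$, a finite set $A$ of simple closed paths can be partitioned into at most $(s+2)^C$ sets $A'$ with $\Delta(A')\leq\kappa^s\Delta(A)$.
\end{lemma}

\begin{proof}
Suppose $\varepsilon=\Delta(A)>0$, and fix a merge $v$. Consider the crossings of $A$ that begin at $v$. Each has a shortest prefix on which $\Delta\leq\varepsilon$, and we claim that these prefixes all equal one path $w_0$. If two differed, they would diverge after a common prefix $y$ with $\Delta(y)>\varepsilon$. Both occur in $A$ after $\lt$ and after $\rt$, so $y$ would be a crossing, a contradiction.

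By \eqref{eq:contract}, a crossing $w$ from $v$ with $\Delta(w)\geq\kappa^s\varepsilon$ is $w_0$ followed by at most $s$ edges. By Lemma~\ref{lem:BS}, there are at most $(s+2)^C$ of these. Order the forward rays from $v$ lexicographically from left to right. Each such $w$ cuts this order between the rays beginning with $w\lt$ and those beginning with $w\rt$.

For $\beta\in A$, let $\eta_v(\beta)$ be the rightmost ray that $\beta$ follows after entering $v$ along $\lt$, or $-\infty$ if there is none. If $\lt w\rt$ occurs in $\beta$, then $\eta_v(\beta)$ lies to the right of the cut. If $\rt w\lt$ occurs in $\beta$, then it lies to the left, because $\beta$ has no crossings. It therefore suffices to partition $A$ by the positions of the rays $\eta_v(\beta)$ among the cuts, for all merges $v$.
\end{proof}

\subsection{Curves whose crossings are long}

\begin{lemma}\label{lem:structure}
Let $t\geq10$ be an integer, and let $A$ be a set of simple closed paths of length at most $Kt$, all of whose crossings are longer than $t$. Then $A$ is covered by at most $C(K)$ families $\{T_{P'}^n\beta_0:n\in\Z^{P'}\}$. Here $\beta_0$ is simple, $P'$ is a possibly empty multicurve whose components all cross $\beta_0$, and $i(\beta_0,P')\leq2K$.
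\end{lemma}

\begin{proof}
Call a path $w$ of length $t$ a \emph{fork} if both $w\lt$ and $w\rt$ occur in $A$. Two forks cannot end at the same vertex, since their longest common suffix would be a crossing shorter than $t$. So there are boundedly many forks, and it suffices to cover the set $A'$ of members of $A$ that contain exactly a given set of forks.

If that set is empty, then $A'$ has no crossings. By Lemma~\ref{lem:flat} with $\varepsilon=0$, a system made of members of $A'$ is determined by its weights. So their weight vectors are linearly independent, and $A'$ has bounded size.

Otherwise, call a fork \emph{periodic} if its least period is at most $t/10$. It then winds around a primitive closed path $c$ with $|c|\leq t/10$. Let $P'$ be the set of unoriented curves obtained from the periodic forks in $A'$. Discarding boundedly many members of $A'$, we consider $\beta\in A'$ not belonging to $P'$. An \emph{overlap} is the intersection of a lift of $\beta$ with a lift $\tilde c$ of some $c\in P'$. Every $\tilde c$ has an overlap of length at least $t$. We make three observations.

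\emph{First, $P'$ is a multicurve.} Distinct lifts of its curves share fewer than $t/5$ edges, by the periodicity theorem of Fine--Wilf \cite{FW}. Every segment of such a lift of length at most $0.9t$ lies in a lift of $\beta$. So two linked lifts of $P'$ would give two linked lifts of $\beta$.

\emph{Second, an overlap of length at least $|c|$ comes from a lift of $\beta$ linked with $\tilde c$.} If that lift joined and left $\tilde c$ on the same side, it would be linked with its own translate by one period of $\tilde c$.

\emph{Third, all lifts of $\beta$ linked with $\tilde c$ turn the same way on meeting it, and the lengths of their overlaps differ by at most $|c|$.} Draw $\beta$ embedded in a thin neighborhood of the track, and take a linked lift with an overlap of length at least $t$. Its translates cut the strip around $\tilde c$ into pieces. Any other linked lift crosses the strip within one piece. So, on each side of $\tilde c$, its point of attachment lies within one period after that of a single translate.

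Thus the linked overlaps have length at least $0.9t$. Along a lift of $\beta$, two of them share fewer than $0.2t$ edges. Hence $i(\beta,P')\leq|\beta|/(0.7t)\leq2K$.

Deleting one period from every linked overlap with a lift of $c$ applies $T_c$ or $T_c^{-1}$ to $\beta$. For each $c$, delete as many periods as possible without making one of these overlaps shorter than $t$; if one is already shorter, delete none. This leaves the lengths of the other linked overlaps unchanged and creates no new subpath of length $t+1$. In the resulting curve $\beta_0$, every overlap with a lift of $c$ is shorter than $t+2|c|$. So each periodic fork occurs at most $4K$ times in $\beta_0$. Any other fork occurs at most $10K$ times, since its occurrences are more than $t/10$ apart.

A path of length $t$ in $A$ that is not a fork has only one continuation in $A$. In particular $\beta_0$ contains a fork, since otherwise $\beta$ would equal $\beta_0$ and contain none. It follows that $\beta_0$ is determined by the cyclic list of its forks and the edge following each. There are boundedly many such lists.
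\end{proof}

\subsection{Recognizing a twist family}\label{sub:proof2}

Here is the plan. Up to exponentially small errors, the lengths in a twist family are the values of an affine function. We use the linear relations among these values to sort the corresponding curves on $S'$ into a few sets whose crossings are all long. These sets lie in twist families by Lemma~\ref{lem:structure}, and Appendix~\ref{app:zeros} turns the many coincidences into an identity.

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Constants may now depend on $\rho$, $P$, and $\gamma$. Let $P$ have $k$ components, let $L$ be a large integer, and let $Q=\Z^P\cap[L,2L]^P$. By Section~\ref{sub:twist}, there is an affine function $\varphi$ with positive slopes such that
\[
\log F(\rho(T_P^n\gamma))=\varphi(n)+O(e^{-cL})\qquad(n\in Q).
\]
For each $n\in Q$, choose a simple curve $\beta_n$ on $S'$ with $F(\sigma(\beta_n))=F(\rho(T_P^n\gamma))$. One of our finitely many tracks carries $\beta_n$ for all $n$ in a set $Q'\subset Q$ of size at least $cL^k$. By \eqref{eq:length}, there is $\delta>0$ such that, for large $L$,
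\begin{equation}\label{eq:affine}
cL\leq|\beta_n|\leq CL,\qquad|\ell(\beta_n)-\varphi(n)|\leq e^{-2\delta L}\qquad(n\in Q').
\end{equation}
For $I\subset Q'$, write $\Delta(I)=\Delta(\{\beta_n:n\in I\})$.

\begin{claim}\label{clm:few}
$Q'$ can be partitioned into at most $(\log L)^C$ sets $I$ with $\Delta(I)\leq e^{-\delta L}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:few}]
Let $z_n$ be the integer vector consisting of the weights of $\beta_n$, the vector $n$, and the number $1$. It has bounded dimension and entries of size at most $CL$. By Cramer's rule, there is $C_0$ with the following property. If $z_n+z_{n'}$ lies in the span of $\{z_i:i\in I'\}$, then
\begin{equation}\label{eq:relation}
q(z_n+z_{n'})=\sum_{i\in I'}q_iz_i
\end{equation}
for integers $q\geq1$ and $q_i$ with $2q+\sum|q_i|\leq L^{C_0}$.

Suppose $\Delta(I)>e^{-\delta L}$. Lemma~\ref{lem:partition}, with $s=O(\log L)$, partitions $I$ into at most $(\log L)^C$ sets $I'$ with
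\[
\Delta(I')\leq L^{-C_0-2}\Delta(I).
\]
We show that the vectors indexed by each $I'$ span a smaller space than those indexed by $I$. The claim then follows after boundedly many repetitions.

If some $I'$ has the same span as $I$, choose $n,n'\in I$ with $\Delta(\{\beta_n,\beta_{n'}\})=\Delta(I)$ and take a relation \eqref{eq:relation}. Move its negative terms to the left. The two sides now describe systems $U$ and $V$ with the same weights, where $U$ contains $\beta_n$ and $\beta_{n'}$, and $V$ uses only curves indexed by $I'$. The values of $\varphi$ cancel, so \eqref{eq:affine} gives $\ell(U)-\ell(V)\leq L^{C_0}e^{-2\delta L}$. On the other hand, $|V|\leq CL^{C_0+1}$, so Lemma~\ref{lem:convex} gives
\[
\ell(U)-\ell(V)\geq(c-C/L)\,\Delta(I).
\]
For large $L$ this contradicts $\Delta(I)>e^{-\delta L}$.
\end{proof}

By \eqref{eq:contract}, the crossings within each of these sets are longer than $cL$. Lemma~\ref{lem:structure} therefore covers $\{\beta_n:n\in Q'\}$ by at most $(\log L)^C$ families $\{T_{P'}^m\beta\}$, with $i(\beta,P')$ bounded independently of $L$. For each family, consider
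\[
E(n,m)=F(\rho(T_P^n\gamma))-F(\sigma(T_{P'}^m\beta)),\qquad(n,m)\in\R^P\times\R^{P'}.
\]
Let $X(n)$ and $Y(m)$ be the two positive matrices \eqref{eq:normal}. If $F=\tr$, then $E$ is an exponential sum with boundedly many terms. If $F=\lambda$, then $E$ is real analytic by the Perron--Frobenius theorem, and it is an eigenvalue of $X\otimes1-1\otimes Y$. The coefficients of the characteristic polynomial of that matrix are exponential sums with boundedly many terms.

In either case, Lemma~\ref{lem:zeros} covers the integer zeros of $E$ by boundedly many affine subspaces, each containing an integer point, on which $E$ vanishes identically. The projections to $\R^P$ of these subspaces, over all the families, cover $Q'$. A proper affine subspace of $\R^P$ contains at most $(L+1)^{k-1}$ points of $Q$. So, for large $L$, one of the subspaces projects onto $\R^P$. An affine section of this projection through an integer point gives the map $m$.
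\end{proof}
\setcounter{claim}{0}

\section{Rigidity of the simple trace and radius sets}\label{sec:rigidity}

We now apply Theorem~\ref{thm:twist} to prove Theorem~\ref{thm:main}. Replacing $\gamma$ and $\beta$ by integer twists, we may assume that $m$ is linear. We delete the components of $P'$ on which it vanishes. By \eqref{eq:normal}, the conclusion of Theorem~\ref{thm:twist} becomes
\begin{equation}\label{eq:identity}
F\Bigl(\prod_{j=1}^{r}D_j^{n_{c(j)}}M_j\Bigr)=F\Bigl(\prod_{j=1}^{r'}(D'_j)^{m_j(n)}M'_j\Bigr)\qquad(n\in\R^P).
\end{equation}
Each $m_j$ is a non-zero linear form, which depends only on the component of $P'$ being crossed. We write $x'_j$ for the analogues on $S'$ of the elements $x_j$.

\begin{lemma}\label{lem:variables}
Each $m_j$ is a multiple of a single variable $n_c$, and every variable occurs on the right of \eqref{eq:identity}. Suppose that two variables each occur in only one factor on the left. Then $N\geq N'$. If $N=N'$, each of them occurs in only one factor on the right, and the corresponding diagonal factors have the same entries, in the same or the reverse order.
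\end{lemma}

\begin{proof}
By \eqref{eq:growth} and homogeneity, $\sum\log\|D_j^{n_{c(j)}}\|=\sum\log\|(D'_j)^{m_j(n)}\|$. Each summand is convex, and it fails to be differentiable exactly where its exponent vanishes. Comparing these hyperplanes proves the first statement.

Let the two variables be $a$ and $a'$. Divide both sides by their common exponential growth in $a'$, and let $a'\to+\infty$. We obtain an equality of traces in which the factors containing $a'$ are replaced by coordinate projections. As a function of $a$, the left side is a positive combination of $N$ distinct exponentials. If $a$ occurs in $q$ factors on the right, that side is a positive combination of exponentials whose exponents form a sum of $q$ sets of $N'$ real numbers. Such a sum has at least $1+q(N'-1)$ elements. The two sets of exponents are equal, and the lemma follows.
\end{proof}

We also need two quantities attached to a Hitchin representation. The \emph{Hilbert length} of a curve is $H(\gamma)=\log\lambda(\rho(\gamma))+\log\lambda(\rho(\gamma^{-1}))$. By \eqref{eq:length}, only finitely many simple curves have Hilbert length below a given bound.

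The \emph{shadow} $\sh(G,G')>0$ of two ultraparallel geodesics is a cross-ratio defined in Appendix~\ref{app:pants}. For the axes of two elements, it depends only on the eigenlines and invariant hyperplanes associated with their extreme eigenvalues. It is thus unchanged by simultaneous conjugation and by taking non-zero real powers. The shadow of an orthogeodesic arc is that of the two geodesics joined by a lift of the arc. Neither $H$ nor $\sh$ changes under duality. The following is proved in Appendix~\ref{app:pants}.

\begin{lemma}\label{lem:pants}
For each Hitchin representation there are a constant $C_1$ and a non-increasing function $\varepsilon\colon[1,\infty)\to(0,\infty)$ tending to $0$ with the following property. Consider a pair of pants in the surface with boundary curves $a,b,\mu$. Let $p_a$, $p_b$, and $s$ be the shadows of its simple orthogeodesics from $\mu$ to $a$, to $b$, and to $\mu$. Then
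\begin{enumerate}
\item[(i)] $0\leq H(\mu)-p_a-p_b-2s\leq C_1$;
\item[(ii)] $p_a<H(a)$, and $H(a)-p_a\leq\varepsilon(s)$ if $s\geq1$.
\end{enumerate}
\end{lemma}

The proof of Theorem~\ref{thm:main} uses twists along a carefully chosen pants decomposition. Claim~\ref{clm:conjugate} shows that $\rho$ and $\sigma$ agree on the elements $x_j$ up to real powers. Claim~\ref{clm:pants} identifies the topology of $P'$. Claims~\ref{clm:choice} and~\ref{clm:final} show that the powers are all $1$, and that the agreement extends to the whole group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (iii) implies (i) and (ii). Assume (i) or (ii), so that Theorem~\ref{thm:twist} applies in both directions. Each surface has a multicurve with two components and a simple curve crossing each of them once. Lemma~\ref{lem:variables} therefore gives $N=N'$. By symmetry, we may assume that the genus $g\geq3$ of $S$ is at least that of $S'$.

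Build $S$ from a ring of four-holed spheres $W_1,\dots,W_{g-1}$. Each has two \emph{back} and two \emph{front} boundary curves, and the front curves of each are glued to the back curves of the next. Let $\gamma$ be a simple curve going twice around the ring and crossing each of these $k=2g-2$ curves once. Label them $\alpha_1,\dots,\alpha_k$ in the order crossed, with indices modulo $k$. In $W_l$, choose a curve $\mu_l$ that separates back from front and meets each of the two arcs of $\gamma$ once. There are infinitely many choices, obtained by twisting about the curve in $W_l$ that separates the two arcs.

The curves $\alpha_i$ and $\mu_l$ form a pants decomposition $P$. Call their twist variables $a_i$ and $t_l$. Between $\alpha_i$ and $\alpha_{i+1}$, the curve $\gamma$ crosses one curve $\mu_{l(i)}$, and $l(i-1)\neq l(i)$. We number the crossings so that $c(2i-1)=\alpha_i$. Apply Theorem~\ref{thm:twist} to obtain \eqref{eq:identity}. Twisting $\gamma$ along $P$ does not affect the pattern just described.

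\begin{claim}\label{clm:conjugate}
We may conjugate $\sigma$, replace $(\sigma,\beta)$ by $(\sigma^*,\beta^{-1})$, reverse the orientation of $S'$, and shift the indices so that the following holds. We have $r'=2k$, the $j$-th factors on the two sides of \eqref{eq:identity} contain the same variable, and
\[
\sigma(\beta)=\rho(\gamma),\qquad\sigma(x'_j)=\rho(x_j)^{d_j}.
\]
The non-zero real number $d_j$ depends only on the component of $P'$, and it is positive for odd $j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:conjugate}]
Write the product on the left as $\prod_iD_{2i-1}^{a_i}A_i(t)$, where
\[
A_i(t)=M_{2i-1}D_{2i}^{t_{l(i)}}M_{2i}.
\]
By Lemma~\ref{lem:variables}, each $a_i$ occurs in one factor on the right, with some coefficient $e_i\neq0$. Let $a_{i^+}$ be the next of these variables in the cyclic order on the right. Let $A'_i(t)$ be the totally positive product between their two factors. When $e_i<0$, number the coordinates at the factor of $a_i$ in reverse order, so that this factor is always $D_{2i-1}^{a_i}$.

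Send one variable $a_i$ to $+\infty$ as in Lemma~\ref{lem:variables}, and compare coefficients of exponentials in the others. This gives
\begin{equation}\label{eq:coefficients}
\prod_iA_i(t)_{s_is_{i+1}}=\prod_iA'_i(t)_{s_is_{i^+}}
\end{equation}
for all $s\in\{1,\dots,N\}^k$ having at least one entry equal to $1$.

Fix $i\neq j$ and set all other entries of $s$ equal to $1$; recall that $k\geq4$. Each side of \eqref{eq:coefficients} becomes a matrix indexed by $(s_i,s_j)$. It has rank one if $i$ and $j$ are not adjacent in the cyclic order on that side. Otherwise it is the block between them, or its transpose, multiplied on both sides by positive diagonal matrices. So the two cyclic orders agree up to reversal. Comparing signs of $2\times2$ minors shows that all $e_i$ have the same sign.

Passing to $(\sigma^*,\beta^{-1})$ preserves the function on the right of \eqref{eq:identity} and reverses its cyclic order. Reversing the orientation of $S'$ changes the sign of $m$. So we may assume that $i^+=i+1$ and $e_i>0$ for all $i$. We then have unique expressions
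\[
A'_i=\phi_i\,\Lambda_i^{-1}A_i\,\Lambda'_{i+1},
\]
where $\phi_i(t)>0$, and $\Lambda_i(t)$ and $\Lambda'_{i+1}(t)$ are positive diagonal matrices with first entry $1$. Varying only $s_i$ in \eqref{eq:coefficients} shows that $\Lambda'_i=\Lambda_i$.

Suppose that $A'_i$ had a factor containing $t_l$ with $l\neq l(i)$. As $t_l\to\infty$, it would converge projectively to a positive matrix of rank one. This is impossible, because the ratio $A_{11}A_{22}/(A_{12}A_{21})$ is the same for $A'_i$ as for $A_i$, where it exceeds $1$ and is independent of $t_l$. Thus $A'_i$, $\Lambda_i$, and $\Lambda_{i+1}$ depend only on $t_{l(i)}$. Since $l(i-1)\neq l(i)$, each $\Lambda_i$ is constant. Taking determinants, so is each $\phi_i$. The entries of $A'_i$ are therefore sums of $N$ exponentials, and the count in Lemma~\ref{lem:variables} shows that $A'_i$ has exactly one diagonal factor.

Rescaling the bases at the odd gates by the matrices $\Lambda_i$, we have $A'_i=A_i$ in $\PGL_N(\R)$. In the basis at the first gate, put $R_i=A_1(0)\cdots A_{i-1}(0)$. Then
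\[
\rho(\gamma)=R_{k+1},\qquad
\rho(x_{2i-1})^{a_i}=R_iD_{2i-1}^{a_i}R_i^{-1},\qquad
\rho(x_{2i})^{t_{l(i)}}=R_iA_i(t)A_i(0)^{-1}R_i^{-1}.
\]
The same formulas give $\sigma(\beta)$ and $\sigma(x'_j)^{m_j(n)}$, which proves the claim.
\end{proof}

\begin{claim}\label{clm:pants}
$P'$ is a pants decomposition consisting of curves $\alpha'_i$ and $\mu'_l$, which $\beta$ crosses in the same order as $\gamma$ crosses $\alpha_i$ and $\mu_l$. Each pair of pants is bounded by one curve $\mu'_l$ and two curves $\alpha'_i$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:pants}]
Distinct variables belong to distinct components of $P'$. There are $3g-3$ variables, and $S'$ has genus at most $g$. So $S'$ has genus $g$, and $P'$ is a pants decomposition with one component for each variable. Every arc of $\beta$ in a pair of pants joins a curve $\alpha'_i$, which $\beta$ crosses once, to a curve $\mu'_l$, which it crosses twice. Counting endpoints gives the last statement.
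\end{proof}

Thus the four boundary curves of $W_l$ correspond to the four curves adjacent to $\mu'_l$. We do not yet know that $\mu'_l$ divides them into the same two pairs.

\begin{claim}\label{clm:choice}
For a suitable choice of $P$ and $\gamma$, we have $d_j=1$ for all odd $j$, and each $\mu'_l$ separates the two back curves from the two front curves.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:choice}]
Take $C_1$ and $\varepsilon$ in Lemma~\ref{lem:pants} to work for both $\rho$ and $\sigma$. We first arrange that
\begin{equation}\label{eq:generic}
|H(a)+H(b)-H(c)-H(d)|>C_1+3
\end{equation}
whenever $a,b,c,d$ are distinct curves among the $\alpha_i$. Weighted simple curves are dense in the space of measured laminations. So there is a simple curve $\nu$ whose intersection numbers with the $\alpha_i$ are nearly proportional to $3^i$. By \eqref{eq:growth},
\[
H(T_\nu^n\alpha_i)=n\,i(\nu,\alpha_i)H(\nu)+O(1)\qquad(n\geq0).
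\]
Applying a high power of $T_\nu$ to the whole configuration gives \eqref{eq:generic}.

Now fix the $\alpha_i$, and take a sequence of choices of the $\mu_l$ with $H(\mu_l)\to\infty$ for every $l$. Apply Claims~\ref{clm:conjugate} and~\ref{clm:pants} to each term. We show that every sufficiently late term works.

Fix $l$ and omit it from the notation. For a boundary curve $a$ of $W$, let $p_a$ be the shadow of the simple orthogeodesic from $\mu$ to $a$. It is the shadow of the axes of two consecutive elements $x_j$. By Claim~\ref{clm:conjugate}, it equals the corresponding shadow from $\mu'$ to $a'$. Let $s_1,s_2$ be the shadows from $\mu$ to itself in the two adjacent pairs of pants, and define $s'_1,s'_2$ likewise.

Lemma~\ref{lem:pants} for $\rho$ shows that $s_1,s_2\to\infty$, and hence that
\begin{equation}\label{eq:limit}
p_a\to H(a),\qquad p_a<H(a).
\end{equation}
Subtract the two instances of Lemma~\ref{lem:pants}(i) on either side of $\mu$, and do the same for $\mu'$. By \eqref{eq:generic}, eventually
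\[
|s_1-s_2|\geq1,\qquad|s'_1-s'_2|\geq1 .
\]

In particular, one pair of pants adjacent to $\mu'$ has $s'\geq1$. By Lemma~\ref{lem:pants}(ii), its other two boundary curves have bounded Hilbert length. If $H(\mu')$ were bounded along a subsequence, there would be only finitely many possibilities for this pair of pants. Some $p_a$ would then be constant along a subsequence, contrary to \eqref{eq:limit}.

So $H(\mu')\to\infty$. Lemma~\ref{lem:pants} for $\sigma$ now gives $s'_1,s'_2\to\infty$ and $H(a')\to H(a)$. Simple Hilbert lengths form a closed discrete set, so eventually $H(a')=H(a)$. Since $H(a')=d_jH(a)$ for the corresponding odd $j$, we get $d_j=1$.

Finally, let $x$ and $y$ be consecutive elements $x_j$ representing $a$ and $\mu$, and let $G$ be the axis of $y$. The shadow from $\mu$ to itself on the side of $a$ is $\sh(G,xG)$. As $d_j=1$, it equals the shadow from $\mu'$ to itself on the side of $a'$. Since $s_1\neq s_2$, curves on the same side of $\mu'$ correspond to curves on the same side of $\mu$.
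\end{proof}

Fix such a choice. Then $\beta$ crosses each $\mu'_l$ twice in the same direction, just as $\gamma$ crosses $\mu_l$. So the ribbon graphs $P\cup\gamma$ and $P'\cup\beta$ are isomorphic. Their complementary regions are discs, and the isomorphism extends to a homeomorphism $f\colon S\to S'$. We may choose $f_*$ to take $\gamma$ to $\beta$ and $x_j$ to $x'_j$. Use it to identify the two groups.

\begin{claim}\label{clm:final}
$\sigma=\rho$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:final}]
Let $\Gamma$ be the subgroup on which $\sigma$ and $\rho$ agree. It contains $\gamma$ and every $x_j$ with $j$ odd.

Let $j$ and $j'$ be the two crossings with some $\mu_l$. Put $x=x_{j-1}$, $y=x_j$, and $d=d_j=d_{j'}$. The elements $x$ and $y$ generate the group of the pair of pants behind $\mu_l$, and its third boundary curve is $yx^{-1}$. The second crossing enters from that third curve. So there is $h\in\pi_1(S)$ with
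\[
hyh^{-1}=x_{j'},\qquad h(yx^{-1})h^{-1}=x_{j'-1}.
\]
Put $z=\sigma(h)^{-1}\rho(h)$. Applying Claim~\ref{clm:conjugate} at both crossings gives
\[
\rho(y)^d=z\,\rho(y)^dz^{-1},\qquad\rho(y)^d\rho(x)^{-1}=z\,\rho(y)\rho(x)^{-1}z^{-1}.
\]
The first equation says that $z$ is diagonal in the eigenbasis of $\rho(y)$. In that basis, the $(1,1)$ entry of $\rho(x)^{-1}$ is non-zero, because $\xi(x^{-1}y^+)$ is transverse to $\xi(y^-)$. Comparing absolute values of $(1,1)$ entries in the second equation gives $\lambda(\rho(y))^d=\lambda(\rho(y))$. Hence $d=1$.

Now $z$ also commutes with $\rho(x)$. The change of basis between the two eigenbases has no zero entry, so $z$ is scalar. Thus $\Gamma$ contains every $x_j$ and each element $h$.

It follows that $\Gamma$ carries the axis of $\gamma$ to every lift of $\gamma$ that crosses one of the geodesics $G_j$. The preimage of the filling graph $P\cup\gamma$ is connected, so $\Gamma$ acts transitively on all lifts of $\gamma$. It also contains the stabilizer $\langle\gamma\rangle$ of one of them. Therefore $\Gamma=\pi_1(S)$.
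\end{proof}

Undoing the normalizations in Claim~\ref{clm:conjugate} gives (iii).
\end{proof}

\appendix

\section{Integer zeros of exponential sums}\label{app:zeros}

An \emph{exponential sum} on $\R^d$ is a finite sum $\sum a_ie^{\theta_i(z)}$, with non-zero real coefficients and distinct real linear forms $\theta_i$. We use the following theorem.

\begin{theorem}[{Evertse--Schlickewei--Schmidt \cite[Theorem~1.1]{ESS}}]\label{thm:ESS}
Let $a_1,\dots,a_n\in\mathbb{C}^\times$. In a subgroup of $(\mathbb{C}^\times)^n$ of rank $r$, the number of solutions of $a_1x_1+\dots+a_nx_n=1$ with no vanishing subsum is bounded in terms of $n$ and $r$ alone.
\end{theorem}

\begin{lemma}\label{lem:zeros}
Let $E\colon\R^d\to\R$ be real analytic. Suppose that $E$ is a root of a monic polynomial of degree at most $K$ whose coefficients are exponential sums with at most $K$ terms. Then the zeros of $E$ in $\Z^d$ lie in at most $C(d,K)$ affine subspaces, each spanned by integer points, on which $E$ vanishes identically.
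\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Suppose that $E$ is not identically zero. Since it is analytic, it remains a root after we divide the polynomial by the largest possible power of the unknown. The constant coefficient is then a non-zero exponential sum $\sum a_ie^{\theta_i(z)}$, which vanishes wherever $E$ does.

At an integer zero $z$, choose a minimal vanishing subsum and divide it by one of its terms. Theorem~\ref{thm:ESS}, with rank at most $d$, shows that for some $i\neq j$ the number $\theta_i(z)-\theta_j(z)$ belongs to a fixed set of bounded size. So the integer zeros lie in boundedly many affine hyperplanes. The integer points of each form a translate of a lattice of rank less than $d$. Parametrize it by a basis and apply the inductive hypothesis to its affine span.
\end{proof}

\section{Shadows in a pair of pants}\label{app:pants}

We use a symmetrized form of Labourie's cross-ratio \cite{Lab07}. For $z$ in the circle at infinity, let $u_z$ span $\xi^1(z)$ and let $\theta_z$ be a covector with kernel $\xi^{N-1}(z)$. For $z,w\notin\{x,y\}$, put
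\[
[x,y;z,w]=\frac12\log\left|\frac{\theta_x(u_w)\theta_y(u_z)}{\theta_x(u_z)\theta_y(u_w)}\cdot\frac{\theta_z(u_y)\theta_w(u_x)}{\theta_z(u_x)\theta_w(u_y)}\right| .
\]
This is continuous, invariant under $\pi_1(S)$, and additive in the interval from $z$ to $w$. By Theorem~\ref{thm:positive}(iii), it is positive when $x,z,w,y$ are distinct and in cyclic order. So a geodesic $G$ with endpoints $x,y$ defines a measure on each of the two complementary arcs.

If $G'$ is ultraparallel to $G$, we define $\sh(G,G')$ to be the measure of the interval cut off by $G'$. The formula shows that $\sh(G,G')=\sh(G',G)$. It also shows that if $G$ is the axis of $\gamma$, then the interval from $z$ to $\gamma z$ has measure $H(\gamma)$. The argument below is a coarse version of the decompositions of boundary length in \cite{LM}.

\begin{proof}[Proof of Lemma~\ref{lem:pants}]
The group acts cocompactly on distinct triples at infinity. So there is a finite non-decreasing function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that an interval whose orthogonal projection to $G$ has hyperbolic length at most $r$ has measure at most $\omega(r)$.

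Let $h_a$, $h_b$, and $h$ be the hyperbolic lengths of the three orthogeodesics, and let $|a|$ be the hyperbolic length of $a$. A geodesic at distance $r$ from $G$ projects to a segment of length $2v(r)$, where
\[
\sinh v(r)=1/\sinh r,\qquad\cosh v(r)=\coth r,\qquad e^{v(r)}=\coth(r/2).
\]
The three orthogeodesics and the simple orthogeodesic from $a$ to $b$ cut the pair of pants into four right-angled pentagons. Let $x$ be the length of the side on $\mu$ of a pentagon adjacent to $a$. The pentagon formulas \cite[Chapter~2]{Bus} give
\[
\cosh x=\coth h_a\coth(h/2)=e^{v(h)}\cosh v(h_a),\qquad
\sinh(|a|/2)=\cosh(h/2)\sinh v(h_a).
\]
Consequently
\[
0\leq x-v(h_a)-v(h)\leq\log2,\qquad0<|a|-2v(h_a)\leq2\log\cosh(h/2).
\]
The same holds with $b$ in place of $a$.

One period along a lift of $\mu$ thus consists of four intervals of measures $p_a,s,p_b,s$ and four gaps, each projecting to length at most $\log2$. This gives (i), with $C_1=4\omega(\log2)$.

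One period along a lift of $a$ consists of an interval of measure $p_a$ and a non-empty gap. Hence
\[
0<H(a)-p_a\leq\omega\bigl(2\log\cosh(h/2)\bigr).
\]
Since $s\leq\omega(2v(h))$, the length $h$ is bounded above when $s\geq1$, and it tends to $0$ as $s\to\infty$. This gives (ii).
\end{proof}

\end{document}
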